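\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,stmaryrd}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ls}{\lesssim}

\begin{document}

\title[A Point Mass in a 1D Fluid, Uniformly in the Viscosity]{Viscosity-Independent Pointwise Estimates and Long-Time Behavior for a Point Mass in a One-Dimensional Compressible Fluid}
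\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koike proved pointwise estimates for small motions of a one-dimensional viscous barotropic fluid containing a point mass, and deduced that the velocity $V(t)$ of the mass is $O(t^{-3/2})$. The admissible size of the data and the constants in his theorem depend on the viscosity $\nu$. We consider data whose weighted total variation $\delta$ lies below a threshold determined by the pressure law alone. We prove that $\int_t^\infty|V'|\,ds\le C\delta(1+t)^{-3/2}$, together with pointwise estimates for the fluid, uniformly in the viscosity and in the mass. Koike's estimate for the deviation from the diffusion waves holds with the constant $Ce^{C\delta/\nu}$, and the exponential factor is necessary. For small $\nu$ we identify the leading terms of the flow and of the position of the mass on all large time scales. They are governed by slowly shrinking $N$-waves, which can make the mass reverse its direction after a time that is exponentially large in $1/\nu$. The proof treats the space variable as the evolution variable and uses a nonlinear acoustic impedance operator.
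\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Our point of departure is a theorem of Koike~\cite[Theorem~1.2]{K1}. A point mass moves along a line filled with a viscous barotropic fluid, and the system starts from a localized perturbation of rest of size $\delta$. The theorem says that the two characteristic components $u_1,u_2$ of the flow satisfy
\begin{equation}\label{eq:koike}
|u_i-\theta_i|\le C\delta\Psi_i .
\end{equation}
Here $\theta_i$ is a diffusion wave, that is, a self-similar solution of a Burgers equation, and $\Psi_i$ is an algebraic weight of order $t^{-3/2}$ at the point mass. It follows that the velocity of the mass obeys $|V(t)|\le C\delta(1+t)^{-3/2}$, in contrast with the rate $t^{-1/2}$ found by V\'azquez and Zuazua~\cite{VZ} for a Burgers fluid.

Both $C$ and the admissible size of $\delta$ depend on the viscosity $\nu$. The proof perturbs the linearized viscous equations, so it belongs to the regime of small Reynolds number $\delta/\nu$. For fixed data it gives no information as $\nu\to0$, when shocks form.

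We determine here how the theorem depends on $\nu$. The threshold for $\delta$, the algebraic tails $\delta\Psi_i$ and the bound for $V$ turn out to be independent of $\nu$ and of the mass. The constant in~\eqref{eq:koike} is not: it is at most $Ce^{C\delta/\nu}$, and for some data it is at least $e^{\delta/(C\nu)}$. The reason is that the flow stays close to a pair of $N$-waves for an exponentially long time. We follow these waves through their transition to diffusion waves and compute the resulting motion of the mass.

The obstacle is that the smoothing effect of the linearized equations degenerates as $\nu\to0$, so the decay has to come from the nonlinearity. For the Euler equations it comes from estimates for the total variation and for wave interactions. To obtain such estimates with the physical viscosity, we let $x$ play the role of time. An explicit square root of the operator that links stress and strain splits the gradient of the solution into a right-going and a left-going part. Each part solves a scalar equation whose fundamental solution is a probability measure, with source terms that vanish on traveling waves.

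The rest of this section contains the equations, the results, and a comparison with earlier work. Section~\ref{sec:global} proves global existence with a uniform bound for the total variation. Section~\ref{sec:pointwise} proves the uniform pointwise estimates, and Section~\ref{sec:leading} identifies the leading terms. The bounds for the fundamental solution are proved in Appendix~\ref{app}.

\subsection{The Fluid--Point Mass System}
We use the Lagrangian mass coordinate $x\in\R_*=\R\setminus\{0\}$. Let $v=1+\tau$ be the specific volume, $u$ the velocity and $p(v)$ the pressure. The point mass $m$ sits at $x=0$; its physical position is $h(t)$, and $V=h'$. With the stress
\[
\sigma=p(1)-p(v)+\nu u_x/v
\]
and the notation $\llbracket f\rrbracket=f(+0)-f(-0)$, the equations are
\begin{equation}\label{eq:system}
\begin{dcases}
\tau_t=u_x,\quad u_t=\sigma_x, & x\in\R_*,\ t>0,\\
u(\pm0,t)=V(t),\quad mV'(t)=\llbracket\sigma\rrbracket(t), & t>0,\\
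(\tau,u,V)|_{t=0}=(\tau_0,u_0,V_0).
\end{dcases}
\end{equation}
As in~\cite{K1}, $p$ is smooth, $c^2=-p'(1)>0$ and $p''(1)\ne0$. Put $\lambda_1=c$, $\lambda_2=-c$,
\[
u_1=\frac{p''(1)}{4c}\Big(\frac uc-\tau\Big),\qquad u_2=\frac{p''(1)}{4c}\Big(\frac uc+\tau\Big),\qquad M_i=\int_{\R_*}u_{0i}\,dx+\frac{p''(1)}{4c^2}\,mV_0,
\]
where $u_{0i}=u_i|_{t=0}$. The quantities $M_i$ are conserved. The diffusion wave $\Theta_i$ is the solution of
\[
\partial_t\Theta_i+\lambda_i\partial_x\Theta_i+\Theta_i\partial_x\Theta_i=\tfrac\nu2\partial_x^2\Theta_i,\qquad\Theta_i|_{t=0}=M_i\boldsymbol\delta_0,
\]
where $\boldsymbol\delta_s$ denotes the unit mass at $s$. The function in~\eqref{eq:koike} is $\theta_i(x,t)=\Theta_i(x,t+1)$.

\subsection{Main Theorems}
Throughout, $0<\nu\le1$ and $0<m\le1$, and \emph{the constants $\varepsilon_0$, $\delta_0$, $C$ depend only on $p$}. We call the data \emph{admissible} if $\tau_0,u_0\in H^4(\R_*)$ and the compatibility conditions $u_0(\pm0)=V_0$, $m\sigma_0'(\pm0)=\llbracket\sigma_0\rrbracket$ hold, where $\sigma_0=\sigma|_{t=0}$. The $H^4$ norm may be arbitrarily large. Solutions are understood in the class of~\cite{K1}: on each bounded time interval,
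\[
\tau\in C_tH^4\cap C^1_tH^3,\qquad u\in C_tH^4\cap C^1_tH^2,\qquad u_x\in L^2_tH^4,\qquad V\in C^2 .
\]
We measure the data by means of
\[
d(x)=|\tau_0'(x)|+|u_0'(x)|+\nu|u_0''(x)|.
\]
We begin with the existence theorem on which the pointwise estimates rest.

\begin{theorem}\label{thm:global}
There exist $\varepsilon_0,C>0$ such that, for admissible data with $\varepsilon=\int_{\R_*}d(x)\,dx\le\varepsilon_0$, problem~\eqref{eq:system} has a unique global solution, and
\[
\sup_{t\ge0}\int_{\R_*}(|\tau_x|+|u_x|)\,dx+\sup_{x\in\R_*}\int_0^\infty(|\tau_t|+|u_t|+|\sigma_t|)\,dt\le C\varepsilon .
\]
\end{theorem}

For the pointwise estimates, set
\[
\delta=\sup_{R\ge0}\,(1+R)^{3/2}\int_{|x|>R}d(x)\,dx,\qquad\ell(t)=\big[1+(\nu+\delta)t\big]^{1/2},
\]
and, with $i'=3-i$,
\[
\Psi_i(x,t)=\big(|x-\lambda_it|+\ell(t)\big)^{-3/2}+\big(|x-\lambda_{i'}t|^{3/2}+1+t\big)^{-1}.
\]
For fixed $\nu$ this is comparable to the weight in~\eqref{eq:koike}. Our main result is the following.

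\begin{theorem}\label{thm:main}
There exist $\delta_0,C>0$ such that, for admissible data with $\delta\le\delta_0$, the following estimates hold for $x\in\R_*$ and $i=1,2$.
\begin{enumerate}
\item[(i)] For $t\ge0$,
\begin{gather}
|u_i(x,t)|\le\frac{C\delta}{\ell(t)}\exp\Big(-\frac{(x-\lambda_it)^2}{C\ell(t)^2}\Big)+C\delta\Psi_i(x,t),\label{eq:main1}\\
\operatorname{Var}_{\R}u_i(\cdot,t)\le C\delta/\ell(t),\label{eq:mainTV}\\
|V(t)|\le\int_t^\infty|V'(s)|\,ds\le C\delta(1+t)^{-3/2}.\label{eq:mainV}
\end{gather}
\item[(ii)] For $t\ge1/\nu$,
\begin{equation}\label{eq:main2}
|(u_i-\Theta_i)(x,t)|\le Ce^{C\delta/\nu}\,\delta\,\Psi_i(x,t).
\end{equation}
\end{enumerate}
\end{theorem}

For each fixed $\nu$, estimates~\eqref{eq:main1} and~\eqref{eq:main2} give~\eqref{eq:koike}, now with a threshold that does not involve $\nu$. By~\eqref{eq:mainV}, the mass travels a distance at most $C\delta$ whatever the viscosity. Let $h_\infty$ be its final position.

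For small $\nu$, estimate~\eqref{eq:main2} becomes useful only after an exponentially long time. The next theorem gives the leading terms without this delay. Given numbers $A_1,A_2$, put
\[
A_i(t)=\max\Big\{A_i-\frac\nu2\log t,\ M_i,\ 0\Big\},\qquad\cE_i(t)=A_i(t)^{3/2}+\big(A_i(t)-M_i\big)^{3/2},
\]
and define the $N$-waves
\[
\cN_i(x,t)=\begin{dcases}\frac{x-\lambda_it}t&\text{if }-\sqrt{2(A_i(t)-M_i)t}<x-\lambda_it<\sqrt{2A_i(t)t},\\0&\text{otherwise.}\end{dcases}
\]

\begin{theorem}\label{thm:N}
Under the assumptions of Theorem~\ref{thm:main} there are numbers $A_1,A_2\in[0,C\delta]$, depending on the solution, such that for all $t\ge1$, with $\varpi=t^{-1/8}+\nu\log(2/\nu)$,
\begin{gather}
\|u_i(t)-\cN_i(t)\|_{L^2}^2\le C\varpi\,t^{-1/2},\label{eq:N}\\
\bigg|h_\infty-h(t)-\frac{2c}{p''(1)}\Big(\int_{-\infty}^{-ct}u_{01}\,dx+\int_{ct}^\infty u_{02}\,dx\Big)-\frac{2\big(\cE_1(t)-\cE_2(t)\big)}{3p''(1)\sqrt t}\bigg|\le C\varpi\,t^{-1/2}.\label{eq:h}
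\end{gather}
\end{theorem}

A single family of data shows that both~\eqref{eq:mainV} and~\eqref{eq:main2} are of the right form.

\begin{corollary}\label{cor}
Fix $f_1\in C_c^\infty(0,\infty)$ with $\int f_1=0$ and $\sup_x\int_x^\infty f_1=1$, and $f_2\in C_c^\infty(-\infty,0)$ with $f_2\ge0$ and $\int f_2=1$. Let $u_{0i}=\vartheta f_i$ and $V_0=0$, so that $\delta$ is comparable to $\vartheta$. For each sufficiently small $\vartheta>0$ there are $\nu_0,t_0>0$ such that the following holds for $\nu\le\nu_0$ and $m\le1$, with $t_1=e^{\vartheta/(10\nu)}$.
\begin{enumerate}
\item[(i)] $\sup_x|(u_1-\Theta_1)(x,t_1)|/\Psi_1(x,t_1)\ge e^{\vartheta/(50\nu)}\delta$.
\item[(ii)] The quantity $p''(1)\sqrt t\,(h_\infty-h(t))$ is at least $\vartheta^{3/2}/3$ for $t_0\le t\le t_1$, and at most $-\vartheta^{3/2}/3$ for $t\ge e^{3\vartheta/\nu}$.
\end{enumerate}
\end{corollary}

Thus the factor in~\eqref{eq:main2} must be exponential in $\delta/\nu$, and the exponent $3/2$ in~\eqref{eq:mainV} cannot be raised either before or after the transition. Part~(ii) also shows that the mass passes its final position after the time $t_1$ and then turns back.

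\begin{remark}
The number $\delta$ is small if $\sup_x(1+|x|)^{5/2}d(x)$ is small. Our hypothesis allows tails $|x|^{-3/2}$ of one sign, and jumps smoothed at the scale $\nu$. Both are excluded in~\cite{K1}. On the other hand, \cite{K1} allows oscillating tails whose variation decays more slowly than we require, so the two classes of data are not nested.
\end{remark}

\begin{remark}
We do not remove the smallness of the amplitude. The law~\eqref{eq:h} concerns the position, and we do not prove that it may be differentiated pointwise in $t$. The error $\varpi$ is not claimed to be optimal.
\end{remark}

\subsection{Relation to Other Works}
The theorem of~\cite{K1} extends the pointwise theory of Liu and Zeng~\cite{LZ} for the Cauchy problem. Koike later showed that, for small data, the rate $t^{-3/2}$ is attained exactly when $M_1^2\ne M_2^2$, and that $M_1^2-M_2^2$ then decides the eventual sign of $V$~\cite{K2}. He also treated several particles~\cite{K3}. Higher-order expansions for the Cauchy problem are due to Koike~\cite{K4} and to Li, Wang, Song and Xu~\cite{LWSX}. The latter apply a Cole--Hopf transformation to an antiderivative, as we do in Section~\ref{sec:leading}. In all these works $\nu$ is fixed before the size of the data is chosen.

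For $\nu=0$, the decay of the total variation goes back to Glimm and Lax~\cite{GL}. Liu proved pointwise convergence to $N$-waves~\cite{Liu87} and decay estimates for the free piston~\cite{Liu78}. From this theory we take the scheme of Section~\ref{sec:pointwise}, in which the interactions that remain after time $t$ are bounded by the cube of the variation. For the Burgers equation, Hopf~\cite{Hopf} observed that the limits $\nu\to0$ and $t\to\infty$ do not commute, and Kim and Tzavaras~\cite{KT} described the slow passage from $N$-waves to diffusion waves. Theorem~\ref{thm:N} carries this picture over to~\eqref{eq:system}.

Uniform bounds for the total variation were proved by Bianchini and Bressan~\cite{BB05} for artificial viscosity; see Haspot and Jana~\cite{HJ} for a class of nonlinear viscosity matrices. Chen, Kang and Vasseur~\cite{CKV} justified the inviscit limit of the barotropic Navier--Stokes equations to small BV solutions by a method that avoids such bounds. None of these results covers~\eqref{eq:system}, so we prove Theorem~\ref{thm:global} in full. Measuring interactions within one family by a wedge product of gradients is the idea behind the area functional of~\cite{BB02,BB05}, and our estimate for waves of different families is a form of Glimm's functional~\cite{Glimm}. The symbol $s/\sqrt{\nu s+c^2}$ and the transmission coefficient in Lemma~\ref{lem:mass} appear in the linear analysis of~\cite{K1}. The appendix uses the classical minorization argument of Doeblin.

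\section{Global Existence of Solutions}\label{sec:global}

\subsection{Notations and Continuation of Solutions}
We write $A\ls B$ or $A=O(B)$ if $|A|\le CB$ with $C$ depending only on $p$. A change of units depending only on $c$ reduces the problem to $c=1$, still with $\nu,m\le1$. It changes $\delta$, the weights and the time thresholds by fixed factors only. We also assume $p(1)=0$, and put $\kappa=p''(1)/2$ and $U=(\tau,u)$.

Until the end of Section~\ref{sec:diffusion} we use $(x/\nu,t/\nu)$ as independent variables. The viscosity then equals $1$, the number $\varepsilon$ is unchanged, and the new mass satisfies
\[
m\le L,\qquad\text{where }L=1/\nu\ge1 .
\]
The definition of the stress becomes
\begin{equation}\label{eq:ode}
u_x=v_t=v\big(\sigma+p(v)\big).
\end{equation}
The system is invariant under $(x,u,V)\mapsto(-x,-u,-V)$, so we usually argue on $x>0$ only. We fix a small $\varepsilon_*>0$ depending only on $p$ and consider the condition
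\begin{equation}\label{eq:small}
|v-1|+|v_t|\le\varepsilon_* .
\end{equation}

We use the local existence theorem~\cite[Theorem~2.1]{K1}: admissible data with $\inf v_0>0$ generate a unique solution for a time that depends only on the parameters, on $\inf v_0$ and on the $H^4$ norm of the data. It is stated there for $m=1$, to which the general case reduces by a dilation.

\begin{lemma}\label{lem:cont}
The solution can be continued as long as~\eqref{eq:small} holds.
\end{lemma}
\begin{proof}
We bound the $H^4$ norm on a bounded time interval; here the bounds may depend on the data and on $m$. For $k=0,1,2$,
\[
\frac12\frac d{dt}\Big(\|\partial_t^ku\|_{L^2}^2+m|V^{(k)}|^2\Big)=-\int\partial_t^k\sigma\,\partial_t^ku_x\,dx .
\]
By~\eqref{eq:small}, $\partial_t^k\sigma-\partial_t^ku_x/v$ is $O(|\tau|)$, $O(|u_x|)$ and $O(|u_x|+|u_{xt}|)$ in the three cases. Since $\tau_t=u_x$, Gronwall's inequality bounds $\partial_t^ku$ in $L^\infty_tL^2\cap L^2_tH^1$.

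Next, $\sigma_x=u_t$, and the ordinary differential equation~\eqref{eq:ode} bounds $\tau$ in $L^\infty_tH^j$ in terms of $\sigma$ in $L^2_tH^j$ for $j\le4$. We obtain successively bounds for $\sigma,\tau,u_x$ in $L_t^\infty H^2$, for $\sigma_t,u_{xt}$ in $L_t^\infty H^1\cap L_t^2H^2$, for $\sigma$ in $L_t^\infty H^3\cap L_t^2H^4$, and for $\tau,u$ in $L^\infty_tH^4$.
\end{proof}

In the rest of this section we work on an interval $[0,T]$ where~\eqref{eq:small} holds. All operators below are causal, and norms and integrals of the solution in $t$ refer to this interval. We write $\|\cdot\|$ for the $L^1(dt)$ norm, or the total mass of a measure. Functions on which the operators act are extended by zero to $t<0$. A subscript $t$ denotes the derivative taken in $t>0$, whereas $\partial_t$ denotes the distributional derivative of the extension. A weight $\omega>0$ is called \emph{$\mu$-slow} if $\omega(t)\le e^{\mu|t-s|}\omega(s)$ for all $t,s$.

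\subsection{Decomposition into Right-Going and Left-Going Waves}
Fix $x$ and let $b(v)=-vp'(v)$. Then $b(1)=1$, and $|b(v)-1|\le1/8$ by~\eqref{eq:small}. For $t>s\ge0$ define
\[
E(t,s)=\exp\Big(-\int_s^tb(v)\,dr\Big),\qquad K(t,s)=\frac{v(t)E(t,s)}{\big(\pi\int_s^tv\,dr\big)^{1/2}},\qquad\cK\phi(t)=\int_0^tK(t,s)\phi(s)\,ds,
\]
and let $K(t,s)=0$ for $t<s$. For $v\equiv1$ we write $K_0$ and $\cK_0$. This operator is the convolution with $k_0(z)=e^{-z}(\pi z)^{-1/2}$. With $a(x)=\sup_t|\tau(x,t)|$ we have
\begin{equation}\label{eq:kernel}
|K(s+z,s)-k_0(z)|\ls a(x)\,z^{-1/2}e^{-3z/4}.
\end{equation}

By the beta integral, $\cK^2$ has the kernel $v(t)E(t,s)$. Hence $\cK^2$ is the causal inverse of
\[
\cA\phi=\partial_t(\phi/v)-p'(v)\phi ,
\]
and $\cH=\cA\cK$ satisfies $\cH\cK=I$. We think of $\cH$ as the acoustic impedance. Let $\nabla\phi=(\phi_t,\phi_x)$. Differentiating $\sigma=(\log v)_t-p(v)$ gives $\cA\nabla v=\nabla\sigma$ for $t>0$, that is,
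\begin{equation}\label{eq:gradv}
\nabla v=\cK^2\nabla\sigma+(u_0',\tau_0')\,e_0,\qquad e_0(t)=v(t)E(t,0)/v_0 .
\end{equation}

The derivative $\cK'[\chi]$ of $\cK$ with respect to $v$ in the direction $\chi$ has the kernel $K\gamma_\chi$, where
\begin{equation}\label{eq:gamma}
\gamma_\chi(t,s)=\frac{\chi(t)}{v(t)}-\int_s^tb'(v)\chi\,dr-\frac{\int_s^t\chi\,dr}{2\int_s^tv\,dr}.
\end{equation}
Since $\partial_xK=K\gamma_{v_x}$ and $(\partial_t+\partial_s)K=K\gamma_{v_t}$,
\begin{equation}\label{eq:comm}
\partial_x\cK=\cK\partial_x+\cK'[v_x],\qquad\partial_t\cK=\cK\partial_t+\cK'[v_t].
\end{equation}

The next lemma shows that $\cH$ loses no derivative on such kernels. We write $[\gamma]_{s,t}=|\gamma(s+0)|+\operatorname{Var}_{(s,t]}\gamma$.

\begin{lemma}\label{lem:arcsine}
If $\gamma$ has locally bounded variation on $[s,\infty)$, then $\cH[K(\cdot,s)\gamma]$ is a measure on $[s,\infty)$, and
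\[
\big\|e^{(\cdot-s)/4}\,\cH[K(\cdot,s)\gamma]\big\|\le\int_0^\infty e^{-5z/8}[\gamma]_{s,s+z}\,dz .
\]
\end{lemma}
\begin{proof}
For $0<y<1$ define $r(y,t)\in(s,t)$ by $\int_s^rv=y\int_s^tv$. Then, for $t>s$,
\[
\cK[K(\cdot,s)\gamma](t)=v(t)E(t,s)\bar\gamma(t),\qquad\bar\gamma(t)=\frac1\pi\int_0^1\frac{\gamma(r(y,t))}{\sqrt{y(1-y)}}\,dy .
\]
Hence $\cH[K(\cdot,s)\gamma]=E(\cdot,s)\,\partial_t(\bar\gamma1_{t>s})$. As $r(y,t)$ increases with $t$, we have $[\bar\gamma]_{s,t}\le[\gamma]_{s,t}$. Now use $E(t,s)\le e^{-7(t-s)/8}$ and integrate by parts.
\end{proof}

Define
\[
f=\sigma_t,\qquad g=\cK\cA u_t,\qquad w_\pm=g\pm f,\qquad W_\pm=(w_\pm,\pm\cK w_\pm).
\]
Thus $\cK g=u_t=\sigma_x$, $g=\cH u_t$ and $W_+-W_-=2\nabla\sigma$. The wave $W_-$ travels to the right and $W_+$ to the left. In our class of solutions $\sigma_t,u_{tt}\in L^2_tH^1$ and $\sigma_{tt}\in L^2_tL^2$. Hence $W_\pm\in H^1(\R_*;L^1(0,T))$, and the computations below are justified for almost every $x$. With $Y\wedge Z=Y_1Z_2-Y_2Z_1$, put
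\[
n(x)=\|W_+(x)\|+\|W_-(x)\|,\qquad\iota(x,s)=\sum_{j,k\in\{+,-\}}\int e^{-|r-s|/2}\,|W_j(x,r)\wedge W_k(x,s)|\,dr .
\]

\begin{proposition}\label{prop:waves}
We have
\begin{equation}\label{eq:waves}
(\partial_x\mp\partial_t\cK)W_\pm=\Sigma_\pm ,
\end{equation}
where $\Sigma_\pm(x)$ are $\R^2$-valued measures in $t$ such that, for every $\frac14$-slow weight $\omega$,
\begin{equation}\label{eq:source}
\|\omega\,\Sigma_\pm(x)\|\ls\int\omega(s)\iota(x,s)\,ds+\omega(0)\,d(x)\big(1+n(x)\big).
\end{equation}
\end{proposition}
\begin{proof}
Let $\cB[Y]=\cK'[v_t]Y_2-\cK'[v_x]Y_1$. From $\sigma_x=u_t$ we get $\partial_xf=\partial_t\cK g-\sigma_0'\boldsymbol\delta_0$. From $u_x=v_t$ and~\eqref{eq:gradv} we get $\partial_x\cK g=\partial_t\cK^2f+u_0'e_{0t}$. We commute by~\eqref{eq:comm} and apply $\cH$ to find
\[
\partial_xg-\partial_t\cK f=\cH\cB[(g,\cK f)]+u_0'\cH e_{0t}.
\]
So the first component of~\eqref{eq:waves} holds with the source
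\[
S_\pm=\tfrac12\cH\cB[W_++W_-]+u_0'\cH e_{0t}\mp\sigma_0'\boldsymbol\delta_0 .
\]
By~\eqref{eq:comm} again, the second holds with the source $\pm\cK S_\pm\mp\cB[W_\pm]=\pm\cK(S_\pm-\cH\cB[W_\pm])$.

The operator $\cK$ is bounded for the norm $\|\omega\,\cdot\|$, and $|\sigma_0'|\ls d$. We have $e_{0t}=\beta e_0$ with $\beta=\sigma+p(v)-b(v)$, so
\[
\cH e_{0t}=\cK\cA e_{0t}=\cK\big(\beta(0)\boldsymbol\delta_0/v_0+\beta_te_0/v\big),\qquad\|\omega\,\cH e_{0t}\|\ls\omega(0)(1+n).
\]

It remains to estimate $\cH\cB[Y]$ for $Y=W_\pm$. By linearity,
\[
\cB[Y]=\int K(\cdot,s)\gamma_{\chi^s}(\cdot,s)\,ds,\qquad\chi^s(r)=\nabla v(r)\wedge Y(s).
\]
The last term of~\eqref{eq:gamma} is half a running weighted mean of $\chi/v$, so its variation does not exceed that of $\chi/v$. Hence $[\gamma_\chi(\cdot,s)]_{s,t}\ls(1+t-s)[\chi]_{s,t}$, and Lemma~\ref{lem:arcsine} gives
\[
\|\omega\,\cH\cB[Y]\|\ls\int\omega(s)\Big(|\chi^s(s)|+\int_{r>s}e^{-(r-s)/2}|(\chi^s)'(r)|\,dr\Big)ds .
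\]
Let $\phi^s(r)=\nabla\sigma(r)\wedge Y(s)$. By~\eqref{eq:gradv},
\[
|\chi^s|\ls\cK^2|\phi^s|+d(x)|Y(s)|\,e_0,\qquad|(\chi^s)'|\ls|\phi^s|+|\chi^s| .
\]
The expression in parentheses is therefore $\ls\int e^{-|r-s|/2}|\phi^s(r)|\,dr+e^{-s/2}d(x)|Y(s)|$. Since $2\nabla\sigma=W_+-W_-$, this proves~\eqref{eq:source}.
\end{proof}

\subsection{The Fundamental Solution}
Extend $v$ by $v(x,T)$ for $t>T$. The following proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:P}
On the half-line $x\ge0$, the operator $\partial_x\mp\partial_t\cK$ has a fundamental solution $P^\alpha_{\pm,x}$ issuing from each point $\alpha=(x',s)$, and Duhamel's formula holds for solutions in $C_xL^1(0,T)$ with measure-valued sources integrable in $x$. For $\mp(x-x')\ge0$, $P^\alpha_{\pm,x}$ is a probability measure on $[s,\infty)$, equal to $\boldsymbol\delta_s$ at $x=x'$; we set it equal to zero for other $x$. If $J$ denotes the interval between $x'$ and $x$, then
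\begin{gather}
\int e^{\mu(t-s-|J|)}\,P^\alpha_{\pm,x}(dt)\le\exp\Big(C\int_J\big(\mu^2+|\mu|a(\xi)\big)\,d\xi\Big)\qquad(|\mu|\le\tfrac12),\label{eq:P1}\\
\int e^{\mu(t-s)}\,P^\alpha_{\pm,x}(dt)\le e^{2\mu|J|}\qquad(0\le\mu\le\tfrac14),\label{eq:P2}\\
\int_J\cK P^\alpha_{\pm,\xi}(t)\,d\xi\le P^\alpha_{\pm,x}\big((t,\infty)\big)\qquad\text{for a.e.\ }t,\label{eq:P3}\\
\big\|P^{(x',s)}_{\pm,x}-P^{(x',s')}_{\pm,x}\big\|\ls(1+|s-s'|)\Big(\sup_Ja+(1+|J|)^{-1/2}\Big).\label{eq:P4}
\end{gather}
Moreover, for all $\alpha,\beta$,
\begin{gather}
\int_0^\infty\!\!\iint e^{-|r-s|/2}\,\big(P^\alpha_{-,x}\otimes P^\beta_{+,x}\big)(dr\,ds)\,dx\ls1,\label{eq:P5}\\
\int_0^\infty\!\!\iint e^{-|r-s|/2}\,\big|P^\alpha_{\pm,x}\otimes P^\beta_{\pm,x}-P^\beta_{\pm,x}\otimes P^\alpha_{\pm,x}\big|(dr\,ds)\,dx\ls1.\label{eq:P6}
\end{gather}
\end{proposition}

We regard $\Sigma_\pm$ as measures in $(x,t)$. They are finite by~\eqref{eq:source}, because $n\in L^2\cap L^\infty$. Also $n(x)\to0$ as $x\to\infty$. So, for $0\le x_0\le x$,
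\begin{equation}\label{eq:duhamel}
W_-(x)=\int P^{(x_0,s)}_{-,x}W_-(x_0,s)\,ds+\int_{\{x'>x_0\}}P^\alpha_{-,x}\,\Sigma_-(d\alpha),\qquad W_+(x)=-\int P^\alpha_{+,x}\,\Sigma_+(d\alpha).
\end{equation}
Both formulas have the form $W=\int P^\alpha\,\Xi(d\alpha)$ with an $\R^2$-valued measure $\Xi$. By antisymmetry,
\begin{equation}\label{eq:wedge}
W(r)\wedge W(s)\,dr\,ds=\frac12\iint\big(P^\alpha\otimes P^\beta-P^\beta\otimes P^\alpha\big)\,\Xi(d\alpha)\wedge\Xi(d\beta).
\end{equation}

\subsection{Transmission and Reflection at the Point Mass}
The waves arriving at the mass are $w_+(+0)$ and $w_-(-0)$. They control all the boundary values, uniformly in $m$.

\begin{lemma}\label{lem:mass}
Let $\mu_m=1/(4+4m)$. For every $\mu_m$-slow weight $\omega$,
\[
\|\omega V'\|+\|\omega W_+(\pm0)\|+\|\omega W_-(\pm0)\|\ls\|\omega w_+(+0)\|+\|\omega w_-(-0)\|+\omega(0)\varepsilon .
\]
\end{lemma}
\begin{proof}
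Write $V'=\cK_0\beta$, where $\beta=\cK_0(\partial_t+1)V'\in L^1(0,T)$. On either side of the mass,
\[
g(\pm0)=\cH\cK_0\beta=\beta+R_\pm\beta,\qquad R_\pm\beta=\int\cH[K(\cdot,s)\gamma]\,\beta(s)\,ds,\qquad\gamma=\frac{K_0(\cdot,s)}{K(\cdot,s)}-1 .
\]
By~\eqref{eq:small}, $[\gamma]_{s,s+z}\ls\varepsilon_*(1+z)e^{z/8}$. So Lemma~\ref{lem:arcsine} gives $\|\omega R_\pm\beta\|\ls\varepsilon_*\|\omega\beta\|$.

Newton's law gives $m\partial_tV'=\llbracket f\rrbracket+\llbracket\sigma_0\rrbracket\boldsymbol\delta_0$, that is,
\[
(2+m\partial_t\cK_0)\beta=w_+(+0)+w_-(-0)+\llbracket\sigma_0\rrbracket\boldsymbol\delta_0-(R_++R_-)\beta .
\]
The Laplace symbol of $\partial_t\cK_0$ is $\lambda(s)=s/\sqrt{1+s}$. For $v\equiv1$, the Laplace transform of $P^{(0,0)}_{-,x}$ is $e^{-x\lambda}$. Hence
\[
\frac2{2+m\lambda}=\int_0^\infty e^{-\xi}e^{-m\xi\lambda/2}\,d\xi
\]
is the transform of a probability measure. The integral of $e^{\mu_mt}$ against this measure is $2/(2+m\lambda(-\mu_m))\le2$. Therefore $(2+m\partial_t\cK_0)^{-1}$ has norm at most $1$ for $\|\omega\,\cdot\|$. Absorbing $R_\pm\beta$, we obtain the stated bound for $\|\omega\beta\|$, and hence for $V'$ and $g(\pm0)$. The outgoing waves are recovered from $w_++w_-=2g$.
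\end{proof}

\subsection{Proof of Theorem~\ref{thm:global}}
Let $\fm$ be the sum of $|\Sigma_+|+|\Sigma_-|$ and of the measures $(|V'|+|W_+|+|W_-|)\,dt$ on the two lines $x=\pm0$. Let $\cI_T=\iint\iota\,dx\,ds$. This quantity is finite, continuous in $T$, and zero for $T=0$.

By~\eqref{eq:duhamel} with $x_0=0$, we have $\sup n\le\|\fm\|$, and the waves arriving at the mass have norm at most $\|\Sigma_+\|+\|\Sigma_-\|$. So~\eqref{eq:source} and Lemma~\ref{lem:mass} give $\|\fm\|\ls\cI_T+\varepsilon(1+\|\fm\|)$. On the other hand, \eqref{eq:wedge}, \eqref{eq:P5} and~\eqref{eq:P6} give $\cI_T\ls\|\fm\|^2$. For small $\varepsilon$ we thus have $\cI_T\ls(\varepsilon+\cI_T)^2$. By continuity in $T$,
\begin{equation}\label{eq:BV}
\cI_T\ls\varepsilon^2,\qquad\sup n\le\|\fm\|\ls\varepsilon .
\end{equation}
By~\eqref{eq:gradv} and the definitions,
\begin{equation}\label{eq:recover}
\sigma_t=f,\qquad u_t=\sigma_x=\cK g,\qquad v_t=u_x=\cK^2f+u_0'e_0,\qquad v_x=\cK^3g+\tau_0'e_0 .
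\end{equation}
Hence $\sigma$, $u$ and $v$ have variation $O(\varepsilon)$ in $t$. By~\eqref{eq:ode}, $|v-1|+|v_t|\ls\varepsilon$. This improves~\eqref{eq:small} if $\varepsilon_0$ is small, so the solution is global by Lemma~\ref{lem:cont}.

Finally, \eqref{eq:P3} and~\eqref{eq:duhamel} give $\int\cK|w_\pm|(x,t)\,dx\le\|\fm\|$ for a.e.\ $t$. With~\eqref{eq:kernel} and~\eqref{eq:recover} this bounds the variation in $x$ for a.e.\ $t$, and for every $t$ by lower semicontinuity.\qed

\section{Pointwise Estimates of Solutions}\label{sec:pointwise}
We now prove Theorem~\ref{thm:main}(i). From here on $T=\infty$ in the notation of Section~\ref{sec:global}, and $\varepsilon\le\delta\le\delta_0$.

\subsection{Preliminaries}
We first note that $\tau$, $u$ and $\sigma$ tend to zero as $t\to\infty$ for each $x$, including $x=\pm0$. The limits exist by Theorem~\ref{thm:global}. Those of $u$ and $\sigma$ are constant on each half-line, since otherwise some integral $\int_{x_1}^{x_2}U\,dx$ would be unbounded. By~\eqref{eq:ode}, $\sigma=-p(v)$ in the limit. The energy $\int(u^2/2-\int_1^vp)\,dx+mV^2/2$ does not increase, so by Fatou's lemma the constants are zero.

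In the present variables the expected rates are
\[
\rho(R)=\delta\Big(1+\frac RL\Big)^{-3/2},\qquad\bar\eta(R)=\delta\Big(1+\frac RL\Big)^{-1},\qquad\bar N(R)=\frac{\delta L}{\ell(R)},
\]
where now $\ell(R)=(L^2+DR)^{1/2}$ and $D=1+\delta L\le2L$. We have $\int_{|x|>R}d\le\rho(R)$ and $|\tau_0|+|u_0|+|u_0'|\le\rho(|x|)$. Since $\bar N\le\min\{\delta,(\delta L/R)^{1/2},\delta LR^{-1/2}\}$ and $\ell\le L+R$,
\begin{equation}\label{eq:elem}
\bar N\big(\bar N+(1+R)^{-1/2}\big)\ls\bar\eta,\qquad\bar N\bar\eta\ls\sqrt\delta\,\rho,\qquad\rho(R)\ls\rho(\ell(R))\le\bar N(R).
\end{equation}
We shall often use that $\delta e^{-R/(CL)}\ls\rho(R)$. The quantities to be estimated are the nonincreasing functions
\begin{gather*}
q(R)=\fm\{|x|+t\ge R\}+\rho(R),\qquad N(R)=\sup_{|x|\ge R}n(x)+\rho(R),\\
\eta(R)=N(R)\big(N(R)+(1+R)^{-1/2}\big)+q(R).
\end{gather*}
By~\eqref{eq:BV} and~\eqref{eq:recover}, $q,N\ls\delta$ and $|U|+|\sigma|+|v_t|\ls N(|x|)$. For $x>0$ we abbreviate the outgoing wave $w_-$ by $w$. The first lemma says that far from the mass only this wave matters.

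\begin{lemma}\label{lem:one}
For $x>0$, each of the quantities
\begin{gather*}
\|w_+\|,\quad\|\cK w-w\|,\quad\|2u_t-w\|,\quad\|2\sigma_t+w\|,\quad\|2v_t+w\|,\quad\|v_{tt}\|,\\
\sup_t\big(|u+\tau|+|\sigma-\tau|+|v_t|\big)
\end{gather*}
is $O(\eta(x/2))$.
\end{lemma}
\begin{proof}
By~\eqref{eq:duhamel}, $\|w_+\|\le q(x)$. The function $\cK w-w$ is a linear combination of the components of $W_-$, so we may represent it by~\eqref{eq:duhamel} with $x_0=x/2$. The sources contribute $O(q(x_0))$. By~\eqref{eq:kernel}, the value at $x_0$ is
\[
\iint k_0(z)\,(\boldsymbol\delta_{s+z}-\boldsymbol\delta_s)\,w(x_0,s)\,dz\,ds
\]
up to an error of norm $O(N(x_0)^2)$. So~\eqref{eq:P4} gives the second bound. The next three follow from~\eqref{eq:recover}. Differentiating~\eqref{eq:ode} gives $\|v_{tt}-\sigma_t+v_t\|\ls N(x)^2$, whence the sixth. The last follows by integration from $t=0$.
\end{proof}

The next lemma is an inequality of Oleinik type. This is where the nonlinearity produces decay.

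\begin{lemma}\label{lem:oleinik}
For $x>0$ we have $\|(\kappa v_t-2/x)_+\|\ls\eta(x/4)$.
\end{lemma}
\begin{proof}
Let $\mathbf1$ be the indicator of $t>0$. By~\eqref{eq:comm}, $\partial_t\cK\mathbf1=K(\cdot,0)+\cK'[v_t]\mathbf1$. From~\eqref{eq:gamma},
\begin{align*}
\gamma_{v_t}(t,s)&=v_t(t)\gamma_1(t,s)+O\Big((1+t-s)\int_s^t|v_{tt}|\,dr\Big),\\
\gamma_1(t,s)&=\tfrac12-b'(1)(t-s)+O\big(a\,(1+t-s)\big).
\end{align*}
Since $b'(1)=1-2\kappa$ and $\int zk_0\,dz=\frac12$, we have $\int_0^tK\gamma_1\,ds=\kappa+O(a+e^{-t/2})$. So, by Lemma~\ref{lem:one}, at each point $\xi>0$,
\[
\big\|\cK'[v_t]\mathbf1+\tfrac\kappa2w\big\|\ls\eta(\xi/2).
\]
On $x/2\le\xi\le x$ consider $\Gamma=\mathbf1+\frac\kappa2(\xi-x/2)w$. It is nonnegative at $\xi=x/2$, and
\[
(\partial_\xi+\partial_t\cK)\Gamma=K(\cdot,0)+\big(\cK'[v_t]\mathbf1+\tfrac\kappa2w\big)+\tfrac\kappa2(\xi-x/2)S_- .
\]
The first source is nonnegative, and the other two have total mass $O(x\eta(x/4))$. By Duhamel's formula, the negative part of $\Gamma(x)=1+\kappa xw/4$ has norm $O(x\eta(x/4))$. Divide by $x$ and replace $w$ by $-2v_t$, using Lemma~\ref{lem:one}.
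\end{proof}

We next show that the remaining interactions are cubic in the variation.

\begin{lemma}\label{lem:q}
With $R'=R/128$, we have $q(R)\ls\rho(R)+\delta q(R')+N(R')\eta(R')$.
\end{lemma}
\begin{proof}
Let $\cI(R)$ be the integral of $\iota$ over $\{|x|+s\ge R\}$, and let $Q(R)$ be the mass of $|\Sigma_+|+|\Sigma_-|$ in the same region. Taking $\omega(t)=\min\{1,e^{(|x|+t-R)/4}\}$ in~\eqref{eq:source}, we get $Q(R)\ls\cI(R/2)+\rho(R)$.

Next take $\omega(t)=\min\{1,e^{\mu_m(t-R)}\}$ in Lemma~\ref{lem:mass}. By~\eqref{eq:P2}, a unit source at a point with $|x'|+s\le R/4$ contributes at most $e^{-\mu_mR/2}$ to the weighted norm of the arriving wave. Since $\mu_m\ge1/(8L)$, we conclude that
\[
q(R)\ls Q(R/4)+\rho(R)\ls\cI(R/8)+\rho(R).
\]

It remains to estimate $\cI(R)$, say on $x>0$. Let $x_0=R/8$. In the region $x\ge x_0$ we use~\eqref{eq:duhamel} with this $x_0$, together with~\eqref{eq:wedge}, \eqref{eq:P5} and~\eqref{eq:P6}. The pairs $(\alpha,\beta)$ in which at least one member comes from $\Sigma_\pm$ contribute $O(\delta q(x_0))$. The other pairs contribute at most a constant times
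\[
\iint|W_-(x_0,r)\wedge W_-(x_0,s)|\,dr\,ds\le2\|w(x_0)\|\,\|(\cK w-w)(x_0)\|\ls N(x_0)\eta(x_0/2).
\]
The rest of the region lies in $\{x\le x_0,\ s\ge7x_0\}$. There we use~\eqref{eq:duhamel} starting from the boundary. The pairs with a member in $\{x+t\ge x_0\}$ again contribute $O(\delta q(x_0))$. For the other pairs, both fundamental solutions give mass at most $e^{-x_0}$ to $[7x_0,\infty)$, by~\eqref{eq:P2}. They contribute $O(\delta^2x_0e^{-x_0})=O(\delta\rho(x_0))$.
\end{proof}

\subsection{Decay of the Total Variation}
For $x>0$ let $Z(x,r)=\int_{|t-x|\ge r}|w(x,t)|\,dt$.

\begin{proposition}\label{prop:decay}
If $\delta_0$ is small, then $q\ls\rho$, $N\ls\bar N$ and $\eta\ls\bar\eta$. Moreover,
\begin{equation}\label{eq:tail}
Z(x,r)\ls\bar N(x)e^{-r^2/(C\ell(x)^2)}+\rho(r)\qquad(r\ge\ell(x)).
\end{equation}
\end{proposition}
\begin{proof}
We choose, in this order, a large constant $B_0$, a large constant $B$, and $\delta_0\le B^{-8}$, and prove
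\begin{equation}\label{eq:boot}
q\le B_0\rho,\qquad N\le B\bar N .
\end{equation}
On $[0,L]$ this follows from~\eqref{eq:BV}. Suppose that it holds on $[0,X_*]$, where $X_*\ge L$, and let $X_*\le X\le2X_*$. By monotonicity, \eqref{eq:boot} holds on $[0,X]$ with $3B_0$ and $3B$ in place of $B_0$ and $B$. So $\eta\ls(B^2+B_0)\bar\eta$ there, by~\eqref{eq:elem}. We show that~\eqref{eq:boot} holds at $X$.

\smallskip
\emph{Step 1: the interactions.} By Lemma~\ref{lem:q} and~\eqref{eq:elem},
\[
q(X)\le C\rho(X)\big(1+\delta B_0+\sqrt\delta\,B(B^2+B_0)\big)\le B_0\rho(X)
\]
if $B_0\ge2C$ and $B$ is large. We now regard $B_0$ as fixed. The implicit constants below do not depend on $B$.

\smallskip
\emph{Step 2: the amplitude.} Let $\Upsilon(x,t)=\int_0^t(u-\cK_0\sigma)\,ds$. Lemma~\ref{lem:one} gives
\begin{equation}\label{eq:Ut}
\Upsilon_t=-2\tau+O(\eta(x/2)).
\end{equation}
By~\eqref{eq:system},
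\[
\Upsilon_x+\cK_0\Upsilon_t=\tau-\cK_0^2\sigma-\tau_0+u_0\cK_0\mathbf1 .
\]
Here $\cK_0^2$ is the convolution with $e^{-t}$, and $\sigma=(\log v)_t+\log v+O(\tau^2)$. Also $|\tau(s)-\tau(t)|\ls|t-s|\eta(x/2)$. Hence
\begin{equation}\label{eq:HJ}
|\Upsilon_x+\cK_0\Upsilon_t|\le C\big(\Upsilon_t^2+\beta(x)\big),\qquad\beta(x)=\eta(x/2)^2+\rho(x).
\end{equation}
We have $\int_0^X\beta\ls B^4\delta^2L+\delta L\ls\delta L$. Since $|V(t)|,|\sigma(+0,t)|\le q(t)$, we also have $|\Upsilon(0,t)|\ls\delta L+tq(X)$.

Let $\psi(t)=C_1(\delta L+tq(X))+\epsilon t^2$, with $C_1$ large and $\epsilon>0$. Suppose that
\[
\Omega=\pm\Upsilon-\psi(t)-C_1\int_0^x\beta
\]
is positive somewhere in $[0,X]\times[0,\infty)$. Then it attains a positive maximum at a point with $x,t>0$. At that point $\pm\Upsilon_t=\psi'$ and $\pm\Upsilon_x\ge C_1\beta(x)$. Since $k_0$ decreases, we also have
\[
\cK_0\Omega_t=k_0(t)\big(\Omega(t)-\Omega(0)\big)-\int_0^tk_0'(t-s)\big(\Omega(t)-\Omega(s)\big)\,ds\ge0 .
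\]
So~\eqref{eq:HJ} yields $C_1\beta+\cK_0\psi'\le C(\Upsilon_t^2+\beta)$. If $t\ge1$, then $\Upsilon_t^2\ls\delta\psi'\ls\delta\,\cK_0\psi'$. If $t\le1$, then $\Upsilon_t^2\ls\beta$ by~\eqref{eq:Ut}. Either case is contradictory for large $C_1$ and small $\delta$. Letting $\epsilon\to0$, we obtain
\begin{equation}\label{eq:Ubound}
|\Upsilon(x,t)|\ls\delta L\qquad(x\le X,\ t\le5X).
\end{equation}

Now let $L\le x\le X$ and $\varrho=\sqrt{\delta Lx}\le x$. By~\eqref{eq:Ut} and~\eqref{eq:Ubound}, the mean of $\tau(x,\cdot)$ over any interval of length $\varrho$ in $[0,5x]$ is $O(\delta L/\varrho+\eta(x/2))$. By Lemma~\ref{lem:oleinik}, $\kappa\tau$ increases by at most $2\varrho/x+C\eta(x/4)$ on such an interval. Compare $\kappa\tau(x,t)$ with its mean over $[t,t+\varrho]$, and with its mean over $[t-\varrho,t]$ or, if $t<\varrho$, with its initial value. This gives $|\tau|\ls\sqrt{\delta L/x}+\eta(x/4)$ for $t\le4x$.

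For $t\ge4x$ we integrate $v_t$ from $t=\infty$. By~\eqref{eq:duhamel} and~\eqref{eq:P2}, $\int_{4x}^\infty|w|\,dt\ls q(x)+\delta e^{-x/4}$, so $|\tau|\ls\eta(x/2)$. For $x\le L$ we simply use $a\ls\delta$. Altogether,
\begin{equation}\label{eq:inta}
\int_0^xa(\xi)\,d\xi\ls\sqrt{\delta Lx}+B^2\delta L\log(1+x/L)\ls\sqrt{\delta Lx}\qquad(x\le X).
\end{equation}

\smallskip
\emph{Step 3: localization.} Let $x'\le x\le X$. By~\eqref{eq:inta}, the right-hand side of~\eqref{eq:P1} is at most $Ce^{C\mu^2Dx}$. Optimizing in $\mu$, we find
\begin{equation}\label{eq:dev}
P^{(x',s)}_{-,x}\big\{t:|t-s-(x-x')|\ge r\big\}\ls e^{-r^2/(CDx)}+e^{-r/C}.
\end{equation}
Let $r\ge\ell(x)$, $x_k=2^{-k}x$ and $r_k=(1+2^{-k/4})r/2$. Let $k_*\ge0$ be the first index with $x_{k_*}\le r$. For $k<k_*$ we have $2^k<x/r\le r$, so $r_k-r_{k+1}\ge2^{-k/4}r/C\ge r^{3/4}/C$. Hence~\eqref{eq:duhamel} and~\eqref{eq:dev} give
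\[
Z(x_k,r_k)\le Z(x_{k+1},r_{k+1})+CN(x_{k+1})e^{-2^{k/2}r^2/(CDx)}+C\delta e^{-r^{3/4}/C}+\fm\{x_{k+1}<x'\le x_k\}.
\]
We sum over $k<k_*$, using $N(x_{k+1})\ls2^{k/2}B\bar N(x)$ and $k_*\le1+\log_2r$. The last terms add up to at most $q(r/2)$.

To bound $Z(x_{k_*},r/2)$, use~\eqref{eq:duhamel} from the boundary. A wave issuing from a point with $x'+s\le r/4$ must deviate by $r/4$ over a distance at most $r$. By~\eqref{eq:P1} with a small fixed $|\mu|$ and $a\ls\delta$, the fraction that does so is $O(e^{-r/C})$. The other sources have mass at most $q(r/4)$. Therefore
\begin{equation}\label{eq:tailB}
Z(x,r)\ls B\bar N(x)e^{-r^2/(C\ell(x)^2)}+q(r/4)\qquad(x\le X,\ r\ge\ell(x)).
\end{equation}

\smallskip
\emph{Step 4: the variation.} Write $\ell=\ell(X)$ and $\bar N=\bar N(X)$. Since $N\le C\delta$, there is nothing to prove unless $\ell\ge BL/C$. In that case $\ell^2\le2DX$, $X\ge B\ell/C$ and $X\ge B^2L/C$. In particular,
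\[
\eta(X/4)\ls B\bar N(\delta+X^{-1/2})+\rho(X)\ls\bar N .
\]
Let $r=r_*\ell$, where $r_*\ge1$ will be fixed before $B$, and let $J=[X-r,X+r]$. For large $B$ we have $r\le X/2$. By~\eqref{eq:tailB} and Lemma~\ref{lem:one},
\begin{equation}\label{eq:nX}
n(X)\ls\int_J|v_t(X,t)|\,dt+\big(Be^{-r_*^2/C}+1\big)\bar N .
\end{equation}

Suppose first that $\delta L\ge B^{-3/4}$. Since $\int_0^\infty v_t\,dt=-\tau_0(X)$, we may replace $|v_t|$ by $(\kappa v_t)_+$ in~\eqref{eq:nX}. By Lemma~\ref{lem:oleinik}, the integral is then
\[
\ls r/X+\bar N\ls r_*D/\ell+\bar N\ls r_*B^{3/4}\bar N .
\]

Suppose next that $\delta L\le B^{-3/4}$. Then $\ell$ is comparable to $\sqrt X$, and
\[
\eta(X/2)\ls B\bar N(B\delta L+1)X^{-1/2}+\rho(X)\ls B^{5/4}\bar NX^{-1/2}.
\]
Let $\chi$ be a mollifier of width $\varrho=B^{-1/3}\sqrt X$. Then $\int_J|v_t-\chi*v_t|\,dt\ls\varrho\|v_{tt}\|\ls B^{11/12}\bar N$. By~\eqref{eq:Ut} and~\eqref{eq:Ubound}, on $J$ we have
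\[
\chi*v_t=\chi'*\tau=-\tfrac12\chi''*\Upsilon+O(\bar N/\varrho)=O(\delta L/\varrho^2+\bar N/\varrho),
\]
so $\int_J|\chi*v_t|\,dt\ls r_*B^{2/3}\bar N$.

The same bounds hold at $-X$, and $N(X)\ls n(X)+n(-X)+q(X)$ by~\eqref{eq:duhamel}. In both cases, therefore,
\[
N(X)\le C\big(r_*B^{11/12}+Be^{-r_*^2/C}\big)\bar N\le B\bar N ,
\]
if we choose first $r_*$ and then $B$ large. This proves~\eqref{eq:boot} on $[0,\infty)$. Now~\eqref{eq:tail} follows from~\eqref{eq:tailB}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(i)}
The bound $q\ls\rho$ contains~\eqref{eq:mainV}, because $V(t)\to0$.

Let $x>0$ and $y=x-t$. We claim that
\begin{equation}\label{eq:A}
|U|+|\sigma|+|u_x|\ls\bar N(t)e^{-y^2/(C\ell(t)^2)}+\rho\big(|y|+\ell(t)\big).
\end{equation}
We first prove this with $\bar N(x),\ell(x)$ in place of $\bar N(t),\ell(t)$. By~\eqref{eq:ode} it suffices to treat $U$ and $\sigma$.

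If $|y|\le2\ell(x)$, the claim follows from $N\ls\bar N$. If $y>2\ell(x)$, we integrate~\eqref{eq:recover} from $t=0$ and get $|U|+|\sigma|\ls Z(x,y)+q(x)$. This suffices by~\eqref{eq:tail}, since $y\le x$. If $y<-2\ell(x)$, we integrate from $t=\infty$ and get
\[
|U|+|\sigma|\ls Z(x,|y|/2)+\int_{|y|/2}^\infty|w_+|\,dt+\delta e^{-|y|/4}.
\]
By~\eqref{eq:duhamel} and~\eqref{eq:P2}, the integral is $\ls q(|y|/8)+\delta e^{-|y|/16}$, which again suffices.

If $x/2\le t\le2x$, then $\ell(x)$ and $\ell(t)$ are comparable. Otherwise $|y|\ge(x+t)/3$, and the bound just proved is $\ls\rho(|y|)\ls\rho(|y|+\ell(t))$. This proves~\eqref{eq:A}, and hence~\eqref{eq:main1} for $i=1$ and $x>0$.

Since $u_2=\kappa(u+\tau)/2$, Lemma~\ref{lem:one} (for $x\ge t/2$) and~\eqref{eq:A} (for $x\le t/2$) give
\begin{equation}\label{eq:B}
|u_2|+|u_x|+|U|^2\ls\bar\eta(x+t)\qquad(x>0).
\end{equation}
Where $|y|\ge L(1+t/L)^{2/3}$, the right-hand side of~\eqref{eq:A} is $\ls\rho(|y|)$. Elsewhere $\bar\eta(t)\ls\rho(|y|)$. Thus $|u_2|\ls\min\{\bar\eta(t),\rho(|y|)\}$, which is the second term of $\delta\Psi_2$. By reflection, \eqref{eq:main1} holds in all cases.

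To prove~\eqref{eq:mainTV}, we estimate $\int_0^\infty\cK|w_\pm|(x,t)\,dx$ by~\eqref{eq:P3} and~\eqref{eq:duhamel}. The part of $w_-$ in $x>t/4$ contributes at most $N(t/4)+q(t/4)$. For the rest of $w_-$, and for $w_+$, the sources with $x'+s\ge t/4$ contribute at most $q(t/4)$. The other sources contribute $O(\delta e^{-t/16})$, by~\eqref{eq:P2}. So the integral is $O(\bar N(t))$, and~\eqref{eq:recover} gives the same bound for $\int_{\R_*}|U_x|\,dx$. The jump of $\tau$ at $x=0$ is $O(\rho(t))$ by~\eqref{eq:A}.\qed

\section{Leading Terms of Solutions}\label{sec:leading}

\subsection{An Equation for the Antiderivative}
By~\eqref{eq:system},
\begin{equation}\label{eq:ui}
\partial_tu_i+\lambda_i\partial_xu_i=\tfrac\kappa2(\sigma-\tau)_x .
\end{equation}
Since $\kappa u=u_1+u_2$ and $\kappa\tau=u_2-u_1$, Taylor's formula and~\eqref{eq:B} give, for $x>0$,
\begin{equation}\label{eq:F}
-\tfrac\kappa2(\sigma-\tau)=-\tfrac\kappa2u_x+\tfrac12u_1^2+F,\qquad|F|\ls\bar\eta(x+t)\,|U| .
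\end{equation}
Put $F=0$ for $x<0$, and let $\Phi(x,t)=\int_{\max\{x,0\}}^\infty u_1(x',t)\,dx'$. Then, in the sense of distributions on the whole line,
\begin{equation}\label{eq:Phi}
\Phi_t+\Phi_x-\tfrac12\Phi_x^2-\tfrac12\Phi_{xx}=H_x+F+j(t)1_{x<0}.
\end{equation}
Here $H=-u_2/2$ for $x>0$, $H=-\kappa V/2$ for $x<0$, and $j(t)=\Phi_t(0,t)=\frac\kappa2(V(t)-\sigma(+0,t))$. By Section~\ref{sec:pointwise},
\begin{equation}\label{eq:bounds}
|H|\ls\bar\eta(t),\qquad|j|\ls\rho(t),\qquad|\Phi|+\|U(t)\|_{L^1}\ls\delta L,\qquad\int_{-\infty}^0|u_1|\,dx\ls\delta L\Big(1+\frac tL\Big)^{-1/3}.
\end{equation}
In particular $\Phi(0,t)\to M_1$ as $t\to\infty$. Moreover, since $u_1=\kappa u-u_2$, estimate~\eqref{eq:B} gives
\begin{equation}\label{eq:osc}
|\Phi_x(x,t)-\Phi_x(x',t)|\ls(1+|x-x'|)\,\bar\eta(t).
\end{equation}

Let $G(x,t)=(2\pi t)^{-1/2}e^{-(x-t)^2/(2t)}$. Equation~\eqref{eq:Phi} with zero right-hand side generates the semigroup $\cS(t)\Phi=\log(G(t)*e^\Phi)$, which is a contraction in the maximum norm.

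\begin{lemma}\label{lem:burgers}
For $t\ge T\ge0$ we have $\|\Phi(t)-\cS(t-T)\Phi(T)\|_{L^\infty}\ls\delta L(1+T/L)^{-1/3}$.
\end{lemma}
\begin{proof}
Consider an interval on which $R\le1+t/L\le2R$. Mollify $\Phi$ in $x$ with an even kernel of width $R^{1/3}$. By~\eqref{eq:osc}, this changes $\Phi$ by $O(R^{2/3}\bar\eta)=O(\delta R^{-1/3})$, and it commutes with squaring $\Phi_x$ up to $O(R^{2/3}\bar\eta^2)$. So the mollified function solves the homogeneous equation up to an error
\[
O\big(R^{-1/3}\bar\eta+R^{2/3}\bar\eta^2+\bar\eta\bar N+\rho\big)=O(\delta R^{-4/3}).
\]
By the maximum principle, the deviation from $\cS$ accumulated on the interval is $O(\delta LR^{-1/3})$. Sum over $R=2^k(1+T/L)$, $k\ge0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(ii)}\label{sec:diffusion}
By reflection it suffices to treat $i=1$. Now $t\ge L^2/C$. Let $\Lambda$ denote any quantity of the form $Ce^{C\delta L}$; it absorbs all powers of $D$. Put
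\[
\epsilon=L/\sqrt t,\qquad\xi=(x-t)/\sqrt t,\qquad\zeta=|x-t|+\sqrt t .
\]
Then $\rho(\zeta)$ is comparable to $\delta\epsilon^{3/2}(1+|\xi|)^{-3/2}$, and $\rho(\zeta)\le\Lambda\rho(|x-t|+\ell(t))$. By the Cole--Hopf formula,
\[
\Theta_1=-\bar\phi_x/\bar\phi,\qquad\bar\phi=1+(e^{M_1}-1)\int_x^\infty G(x',t)\,dx',\qquad|\Theta_1|\le\Lambda\delta\epsilon\,e^{-\xi^2/2}.
\]
For $x<0$ this gives $|\Theta_1|\le\Lambda\rho(\zeta)$, while $u_1$ is bounded there by a constant times the second term of $\delta\Psi_1$. So we have to prove
\begin{equation}\label{eq:goal}
|u_1-\Theta_1|\le\Lambda\rho(\zeta)\qquad(x>0).
\end{equation}
If $\epsilon$ is bounded below, or if $1+|\xi|\ge\epsilon^{-1/6}$, then~\eqref{eq:A} shows that even $|u_1|+|\Theta_1|\le\Lambda\rho(\zeta)$. We may therefore assume that $\epsilon$ is small and $1+|\xi|\le\epsilon^{-1/6}$. Then $L\le\zeta\le t$, and
\begin{equation}\label{eq:log}
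\delta L\,t^{-1}\log t\ls\delta\epsilon^{7/4}\ls\rho(\zeta).
\end{equation}

The function $\phi=e^\Phi$ lies between $1/\Lambda$ and $\Lambda$, and by~\eqref{eq:Phi},
\[
\phi_t+\phi_x-\tfrac12\phi_{xx}=(\phi H)_x+\phi\,(F-\Phi_xH)+\phi(0,t)j(t)1_{x<0}.
\]
Write $\phi=\phi^0+\phi^1$, where $\phi^1$ is generated by the first two sources with zero initial value. Let $\Delta\phi(x)=\phi(x+1)-\phi(x)$. We have
\[
\|\Delta G(t)\|_{L^1}\ls t^{-1/2},\qquad\|\Delta G(t)\|_{L^\infty}\ls t^{-1},\qquad\|\Delta G_x(t)\|_{L^1}\ls t^{-1/2}(1+t)^{-1/2}.
\]
Since $|F-\Phi_xH|\ls\bar\eta(t)|U|$, it follows that
\[
|\Delta\phi^1|\le\Lambda\int_0^t\frac{\bar\eta(s)\,ds}{\sqrt{(t-s)(1+t-s)}}+\Lambda\int_0^{t/2}\frac{\bar\eta(s)\,\delta L}t\,ds+\Lambda\int_{t/2}^t\frac{\bar\eta(s)\bar N(s)}{\sqrt{t-s}}\,ds\le\Lambda\delta L\,\frac{\log t}t .
\]

For the other part,
\[
-\phi^0_x(x,t)=\int_0^\infty G(x-r,t)\,(\phi u_1)(r,0)\,dr+\int_0^tG(x,t-r)\,\phi(0,r)j(r)\,dr .
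\]
Both densities are bounded by $\Lambda\rho(r)$, and their integrals over $(0,\infty)$ add up to $e^{M_1}-1$. For $r\le\zeta/4$, both kernels differ from $G(x,t)$ by $O(rt^{-1}e^{-\xi^2/C})$. For $r\ge\zeta/4$ we use that both kernels have bounded integrals in $r$. Hence
\[
|\phi^0_x-\bar\phi_x|\le\Lambda\Big(\frac{e^{-\xi^2/C}}t\int_0^{\zeta}r\rho(r)\,dr+\rho(\zeta)+G(x,t)\int_{\zeta/4}^\infty\rho(r)\,dr\Big)\le\Lambda\rho(\zeta).
\]

With~\eqref{eq:log} we obtain $|\Delta(\phi-\bar\phi)|\le\Lambda\rho(\zeta)$. This bound also holds at the points $x>0$ excluded above, by the bound for $|u_1|+|\Theta_1|$ there. Summing it over $x,x+1,\dots$ gives $|\phi-\bar\phi|\le\Lambda\sqrt t\,\rho(\sqrt t)$. Finally, by~\eqref{eq:osc},
\[
|\Delta\phi+\phi u_1|+|\Delta\bar\phi+\bar\phi\Theta_1|\le\Lambda\delta L/t .
\]
Now~\eqref{eq:goal} follows from the identity $\phi\,(u_1-\Theta_1)=(\phi u_1-\bar\phi\Theta_1)+(\bar\phi-\phi)\Theta_1$.\qed

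\subsection{Proof of Theorem~\ref{thm:N}}
We now undo the dilation by $\nu$, keeping $c=1$. Let $\Phi_i(y,t)=\int_{y+\lambda_it}^\infty u_i(x,t)\,dx$ and $G_\nu(y,t)=(2\pi\nu t)^{-1/2}e^{-y^2/(2\nu t)}$. Lemma~\ref{lem:burgers} and~\eqref{eq:bounds} give, for $t>T\ge1$,
\begin{equation}\label{eq:CH}
\Phi_i(y,t)=\nu\log\int G_\nu(y-y',t-T)\,e^{\Phi_i(y',T)/\nu}\,dy'+O(\delta T^{-1/3}).
\end{equation}
For $i=2$ this follows by reflection, because $\int u_2\,dx=M_2+O(|V|)$.

We define $A_i=\sup_y\Phi_i(y,\nu^{-3})$. The functions $\Phi_i$ are $O(\delta)$ and uniformly Lipschitz in $y$. For $t\le\nu^{-3}$, the kernel $G_\nu(t)$ gives mass at least $\nu^2/C$ to $[-\nu,\nu]$. So~\eqref{eq:CH} implies
\begin{equation}\label{eq:Ai}
\big|A_i-\sup_y\Phi_i(y,T)\big|\ls\delta T^{-1/3}+\nu\log(2/\nu)\qquad(1\le T\le\nu^{-3}).
\end{equation}
The theorem is trivial for bounded $t$, so let $t$ be large.

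\smallskip
\emph{The fluid.} Take $T=\min\{t^{3/8},\nu^{-3}\}$. Then $T^{-1/3}$, $T/\sqrt t$ and $\nu\log(2T/\nu)$ are all $O(\varpi)$. By~\eqref{eq:main1}, up to errors $O(T^{-1/3})$, the function $\Phi_i(y',T)$ equals $M_i$ for $y'\le-T$ and $0$ for $y'\ge T$.

Split the integral in~\eqref{eq:CH} at $y'=\pm T$, and let $\xi=y/\sqrt t$. Suppose $|\xi|\le1$. On the two outer pieces we use that $\int_z^\infty e^{-r^2/2}\,dr$ is comparable to $e^{-z_+^2/2}/(1+z_+)$. On the middle piece we use that $\int_{-T}^Te^{\Phi_i/\nu}\,dy'$ lies between $\nu/C$ and $2T$ times the maximum of the integrand. With~\eqref{eq:Ai} this gives
\[
\Phi_i(y,t)=\max\Big\{M_i-\frac{\xi_+^2}2,\ \ A_i-\frac\nu2\log t-\frac{\xi^2}2,\ \ -\frac{\xi_-^2}2\Big\}+O(\varpi).
\]
The same formula holds for $|\xi|\ge1$. There the outer piece containing $y$ dominates, because $\Phi_i=O(\delta)$ is small.

The maximum above equals $\int_{y+\lambda_it}^\infty\cN_i\,dx$. By~\eqref{eq:mainTV}, both $u_i$ and $\cN_i$ have variation $O(t^{-1/2})$. Integration by parts therefore gives
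\[
\int(u_i-\cN_i)(u_i\pm\cN_i)\,dx=O(\varpi t^{-1/2}).
\]
The minus sign gives~\eqref{eq:N}. The plus sign gives
\begin{equation}\label{eq:energy}
\|u_i(t)\|_{L^2}^2=\frac{2^{3/2}\cE_i(t)}{3\sqrt t}+O(\varpi t^{-1/2}).
\end{equation}

\smallskip
\emph{The point mass.} Let $Y_+(t)=\int_0^\infty u_2\,dx$ and $Y_-(t)=\int_{-\infty}^0u_1\,dx$. Both tend to zero, and $Y_\pm'=-\frac\kappa2(V\pm\sigma(\pm0,t))=O(t^{-3/2})$. Adding these equations and using Newton's law, we find
\begin{equation}\label{eq:hY}
h_\infty-h(t)=\kappa^{-1}(Y_++Y_-)(t)+\tfrac m2V(t).
\end{equation}
We integrate~\eqref{eq:ui} for $i=2$ in $x$ and then along the line $x+s=t'$. By~\eqref{eq:F},
\[
Y_+(t')=\int_{t'}^\infty u_{02}\,dx+\int_0^{t'}\Big(-\frac{\kappa\nu}2u_x+\frac12u_1^2+F\Big)(t'-s,s)\,ds .
\]
Average this identity over $t\le t'\le t+\varrho$, where $\varrho=t^{3/4}$. This changes the left-hand side and the data term by $O(\varrho t^{-3/2})$.

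By~\eqref{eq:A}, $|U(x,s)|\ls t^{1/4}(|x-s|+\sqrt t)^{-3/2}$ whenever $x>0$, $s\le2t$ and $x+s\ge t/2$. So $|U|$ has a bounded integral along each of the lines. Consequently $F$ contributes $O(1/t)$, and $u_x$ contributes $O(1/\varrho)$ after integration in $x$.

In the term containing $u_1^2$, replace the strip $t\le x+s\le t+\varrho$ by the strip $t\le2s\le t+\varrho$. For fixed $y=x-s$ this changes the range of $s$ by a set of length at most $|y|$. The error is thus
\[
\ls\varrho^{-1}\int|y|\,t^{1/2}(|y|+\sqrt t)^{-3}\,dy\ls1/\varrho .
\]
Since $\int_{-\infty}^0u_1^2\,dx\ls s^{-4/3}$, and $\cE_1(s)=\cE_1(t)+O(\nu)$ for $t/2\le s\le t$, we conclude from~\eqref{eq:energy} that
\[
Y_+(t)-\int_t^\infty u_{02}\,dx=\frac1{2\varrho}\int_{t/2}^{(t+\varrho)/2}\|u_1(s)\|_{L^2}^2\,ds+O(t^{-3/4})=\frac{\cE_1(t)}{3\sqrt t}+O(\varpi t^{-1/2}).
\]
By reflection, $Y_-(t)-\int_{-\infty}^{-t}u_{01}\,dx=-\cE_2(t)/(3\sqrt t)+O(\varpi t^{-1/2})$. Inserting both in~\eqref{eq:hY} proves~\eqref{eq:h}.\qed

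\subsection{Proof of Corollary~\ref{cor}}
The data vanish near $x=0$, so they are admissible, and $M_1=0$, $M_2=\vartheta$. In this proof the constants may depend on $f_1,f_2$.

Let $\bar U=(\bar\tau,\bar u)$ have the characteristic components $\vartheta f_i(x-\lambda_it)$. It solves the linear inviscid equations and vanishes near $x=0$. By Theorem~\ref{thm:main}(i),
\[
\frac d{dt}\int U\cdot\bar U\,dx=\int(\tau-\sigma)\,\bar u_x\,dx=O\big(\vartheta^2(\vartheta+\nu)\big).
\]
The energy inequality gives $\|U(T)\|_{L^2}^2\le\|\bar U(T)\|_{L^2}^2+C\vartheta^3$. Hence
\[
\|(U-\bar U)(T)\|_{L^2}^2\ls(1+T)\,\vartheta^2(\vartheta+\nu).
\]
Together with the tails in~\eqref{eq:main1}, this yields $\|(U-\bar U)(T)\|_{L^1}\le C_T\vartheta(\vartheta+\nu)^{1/4}$.

Now use~\eqref{eq:Ai}, choosing first $T$ large, then $\vartheta$ small, and then $\nu_0$ small. We obtain $|A_i-\vartheta|\le\vartheta/100$ for $i=1,2$. For $1\le t\le t_1$ it follows that $A_1(t)\ge0.94\,\vartheta$ and $\cE_1(t)-\cE_2(t)\ge\frac34\vartheta^{3/2}$. For $t\ge e^{3\vartheta/\nu}$ we have $\cE_1(t)=0$ and $\cE_2(t)=\vartheta^{3/2}$. Part~(ii) follows from~\eqref{eq:h} if $t_0$ is large and $\nu_0$ is small.

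For part~(i), note that $\Theta_1=0$. By~\eqref{eq:energy}, $\|u_1(t_1)\|_{L^2}\ge\vartheta^{3/4}t_1^{-1/4}/C$, whereas $\delta\|\Psi_1(t_1)\|_{L^2}\ls(\vartheta/t_1)^{1/2}$. The ratio is at least $\vartheta^{1/4}e^{\vartheta/(40\nu)}/C$, which exceeds $e^{\vartheta/(50\nu)}$ for small $\nu$.\qed

\appendix
\section{Proof of the Bounds for the Fundamental Solution}\label{app}
We prove Proposition~\ref{prop:P}. We describe $P_-$; the measures $P_+$ are obtained by reversing the direction of $x$.

\subsection*{Construction}
Let $k(s,z)=K(s+z,s)$, the dependence on $x$ being understood. By~\eqref{eq:small},
\[
|\partial_sk|\ls k,\qquad-\frac{\partial_zk}k=b(v)-\frac{v_t}v+\frac v{2\int_s^{s+z}v}\ge\frac12 .
\]
For a large integer $n$ let $k_n=\min\{k,n\}$, and
\[
\cL_n\varphi(s)=\int_0^\infty k_n(s,z)\varphi'(s+z)\,dz=\int_0^\infty(-\partial_zk_n)(s,z)\big(\varphi(s+z)-\varphi(s)\big)\,dz .
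\]
Without the truncation, this is the adjoint $\cL$ of $-\partial_t\cK$. The operator $\cL_n$ is the bounded generator of a process that jumps forward at the total rate $n$. So it generates Markov operators $P_n(x,x')$ on measures. We have $\int e^{z/2}(k-k_n)\,dz\ls1/n$. Hence, by~\eqref{eq:kernel}, with $a_n=a+1/n$,
\begin{equation}\label{eq:mom}
\int_0^\infty k_n(s,z)e^{\mu z}\,dz=(1-\mu)^{-1/2}+O(a_n)\qquad(|\mu|\le\tfrac12).
\end{equation}
Applying $\cL_n$ to $e^{\mu t}$ gives~\eqref{eq:P1} and~\eqref{eq:P2} for $P_n$, with $a_n$ in place of $a$.

Let $\varphi_n$ solve the backward equation $\partial_x\varphi_n+\cL_n\varphi_n=0$ with a bounded Lipschitz final value. Since
\[
(\cL_n\varphi)'=\cL_n\varphi'+\int_0^\infty\partial_sk_n(s,z)\,\varphi'(s+z)\,dz ,
\]
the maximum principle bounds $\varphi_n'$ on bounded $x$-intervals, uniformly in $n$. As $|(\cL_n-\cL)\varphi|\ls\|\varphi'\|_{L^\infty}/n$, the maximum principle also shows that $\varphi_n$ converges uniformly. The limit is a Lipschitz solution of $\partial_x\varphi+\cL\varphi=0$.

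The measures $P_n(x,x')\boldsymbol\delta_s$ are tight, so they converge weakly to a probability measure $P^{(x',s)}_{-,x}$. Testing the forward equation with $\varphi$ gives Duhamel's formula. Note that $\varphi$ vanishes for $t\ge T$ if its final value does. For bounded, nondecreasing $\varphi\ge0$ with $\varphi'\in C_c$, the identity
\[
\int_{x'}^x\!\!\int\cL\varphi\,dP^\alpha_{-,\xi}\,d\xi=\int\varphi\,dP^\alpha_{-,x}-\varphi(s)
\]
holds in the limit, and it gives~\eqref{eq:P3}.

The left-hand sides of all the other estimates are lower semicontinuous under weak convergence. It is therefore enough to prove them for $P_n$, with $a_n$ in place of $a$ and constants independent of $n$. We drop the index $n$.

\subsection*{Waves of different families}
Let $\psi$ be a bounded function with $\psi'(y)=e^{-|y|/2}$. Then
\[
\frac d{dx}\iint\psi(r-s)\,P^\alpha_{-,x}(dr)P^\beta_{+,x}(ds)=\iint(\cL_r-\cL_s)\psi(r-s)\,P^\alpha_{-,x}(dr)P^\beta_{+,x}(ds),
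\]
where the subscript indicates the variable on which $\cL$ acts. We have $\cL_r\psi(r-s)\ge\psi'(r-s)/C$ and $\cL_s\psi(r-s)\le0$. Integrating over the interval where both measures are nonzero proves~\eqref{eq:P5}.

\subsection*{Waves of the same family}
Let $F_x$, $x\ge x_0$, be an antisymmetric measure in $(r,s)$ that evolves by $P\otimes P$. Put $y=r-s$. The mass $\|F_x\|$ does not increase. By positivity, for bounded $\psi\ge0$,
\begin{equation}\label{eq:kato}
\frac d{dx}\int\psi\,d|F_x|\le\int(\cL_r+\cL_s)\psi\,d|F_x| .
\end{equation}
Take $\psi_\mu=1-e^{-\mu|y|}$ with $0<\mu\le\frac12$. For $y\ge0$,
\[
(\cL_r+\cL_s)\psi_\mu\le\mu e^{-\mu y}\int_0^\infty\big(k(r,z)e^{-\mu z}-k(s,z)e^{\mu z}\big)\,dz+2\mu\int_y^\infty k(s,z)e^{\mu(z-y)}\,dz ,
\]
and the case $y\le0$ is symmetric. We use~\eqref{eq:mom} and the inequality $(1-\mu)^{-1/2}-(1+\mu)^{-1/2}\ge\mu$. They show that there is a constant $C_2\ge1$ such that
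\begin{equation}\label{eq:lyap}
(\cL_r+\cL_s)\psi_\mu\le-\tfrac12\mu^2e^{-\mu|y|}+C\mu e^{-3|y|/4}\qquad\text{if }C_2a(x)\le\mu\le\tfrac12 .
\end{equation}
For $\mu=\frac12$ the right-hand side is at most $-\frac1{16}e^{-|y|/2}+C1_{|y|\le R_0}$, with a constant $R_0$.

The region $|y|\le R_0$ is controlled by cancellation. Let $R_1=R_0+6$. On $1\le z\le R_1$ the jump density $-\partial_zk$ is at least a constant $c_0>0$. So we can write
\[
\cL=\cL'+c_0\big(\mathcal J-(R_1-1)\big),\qquad\mathcal J\varphi(s)=\int_1^{R_1}\varphi(s+z)\,dz ,
\]
where $\cL'$ is again a forward jump generator. Let $P'$ be its evolution. Keeping one term of the Duhamel series,
\[
P(x+1,x)\ge c_0e^{-c_0R_1}\int_x^{x+1}P'(x+1,\xi)\,\mathcal J^*P'(\xi,x)\,d\xi .
\]
The mean displacement under $P'$ over a unit distance is at most $\sup\int k\,dz\le2$. Let $s\le r\le s+R_0$. Then both $P'(\xi,x)\boldsymbol\delta_s$ and $P'(\xi,x)\boldsymbol\delta_r$ give mass at least $\frac12$ to $[s,s+R_0+4]$. Their images under $\mathcal J^*$ both have density at least $\frac12$ on $[s+R_0+5,s+R_0+6]$.

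Hence $P(x+1,x)\boldsymbol\delta_s$ and $P(x+1,x)\boldsymbol\delta_r$ dominate a common measure, whose mass is a constant $c_1>0$. Its tensor square cancels in the evolution of $\boldsymbol\delta_r\otimes\boldsymbol\delta_s-\boldsymbol\delta_s\otimes\boldsymbol\delta_r$. Since $F_x=\frac12\int(\boldsymbol\delta_r\otimes\boldsymbol\delta_s-\boldsymbol\delta_s\otimes\boldsymbol\delta_r)\,dF_x$, we obtain
\[
\|F_{x+1}\|\le\|F_x\|-c_1^2\,|F_x|\{|y|\le R_0\}.
\]
Integration in $x$ gives $\int|F_x|\{|y|\le R_0\}\,dx\ls\|F_{x_0}\|$. If the range of $x$ is bounded, its last unit interval is estimated trivially. Together with~\eqref{eq:kato} and~\eqref{eq:lyap} for $\mu=\frac12$, this yields
\begin{equation}\label{eq:occ}
\int_{x\ge x_0}\int e^{-|y|/2}\,d|F_x|\,dx\ls\|F_{x_0}\| .
\end{equation}
This proves~\eqref{eq:P6}, on taking for $x_0$ the first point at which both fundamental solutions are nonzero.

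Finally we prove~\eqref{eq:P4}. Let $F$ start from $\boldsymbol\delta_s\otimes\boldsymbol\delta_{s'}-\boldsymbol\delta_{s'}\otimes\boldsymbol\delta_s$ at $x'$, and put $\mu=C_2\sup_Ja+|J|^{-1/2}$. If $\mu>\frac12$, there is nothing to prove. Otherwise~\eqref{eq:kato}, \eqref{eq:lyap} and~\eqref{eq:occ} give
\[
\sup_{\xi\in J}\int\psi_\mu\,d|F_\xi|+\mu^2\int_J\!\int e^{-\mu|y|}\,d|F_\xi|\,d\xi\ls\mu(1+|s-s'|).
\]
Since $\mu^2|J|\ge1$ and $\psi_\mu+e^{-\mu|y|}=1$, there is a point $\xi\in J$ with $\|F_\xi\|\ls\mu(1+|s-s'|)$. The same bound then holds for $\|F_x\|$. The measure in~\eqref{eq:P4} is a marginal of $F_x$, so the proof is complete.\qed

\begin{thebibliography}{99}
\bibitem{BB02} S.~Bianchini and A.~Bressan, \emph{On a Lyapunov functional relating shortening curves and viscous conservation laws}, Nonlinear Anal. \textbf{51} (2002), 649--662.
\bibitem{BB05} S.~Bianchini and A.~Bressan, \emph{Vanishing viscosity solutions of nonlinear hyperbolic systems}, Ann. of Math. \textbf{161} (2005), 223--342.
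\bibitem{CKV} G.~Chen, M.-J.~Kang and A.~F.~Vasseur, \emph{From Navier--Stokes to BV solutions of the barotropic Euler equations}, arXiv:2401.09305.
\bibitem{Glimm} J.~Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. \textbf{18} (1965), 697--715.
\bibitem{GL} J.~Glimm and P.~D.~Lax, \emph{Decay of solutions of systems of nonlinear hyperbolic conservation laws}, Mem. Amer. Math. Soc. \textbf{101} (1970).
\bibitem{HJ} B.~Haspot and A.~Jana, \emph{Vanishing viscosity limit for $n\times n$ hyperbolic system of conservation laws in 1-d with nonlinear viscosity: Part-I Uniform BV estimates}, arXiv:2512.15620.
\bibitem{Hopf} E.~Hopf, \emph{The partial differential equation $u_t+uu_x=\mu u_{xx}$}, Comm. Pure Appl. Math. \textbf{3} (1950), 201--230.
\bibitem{KT} Y.~J.~Kim and A.~E.~Tzavaras, \emph{Diffusive $N$-waves and metastability in the Burgers equation}, SIAM J. Math. Anal. \textbf{33} (2001), 607--633.
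\bibitem{K1} K.~Koike, \emph{Long-time behavior of a point mass in a one-dimensional viscous compressible fluid and pointwise estimates of solutions}, J. Differential Equations \textbf{271} (2021), 356--413; arXiv:1904.00992.
\bibitem{K2} K.~Koike, \emph{Refined pointwise estimates for solutions to the 1D barotropic compressible Navier--Stokes equations: An application to the long-time behavior of a point mass}, arXiv:2010.06578.
\bibitem{K3} K.~Koike, \emph{Long-time behavior of several point particles in a 1D viscous compressible fluid}, arXiv:2111.07660.
\bibitem{K4} K.~Koike, \emph{Time-asymptotic expansion with pointwise remainder estimates for 1D viscous compressible flow}, Arch. Ration. Mech. Anal. \textbf{247} (2023).
\bibitem{LWSX} R.~Li, G.~Wang, X.~Song and L.~Xu, \emph{Limiting pointwise decay for the compressible isentropic Navier--Stokes equations}, arXiv:2609.11707.
\bibitem{Liu78} T.-P.~Liu, \emph{The free piston problem for gas dynamics}, J. Differential Equations \textbf{30} (1978), 175--191.
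\bibitem{Liu87} T.-P.~Liu, \emph{Pointwise convergence to $N$-waves for solutions of hyperbolic conservation laws}, Bull. Inst. Math. Acad. Sinica \textbf{15} (1987), 1--17.
\bibitem{LZ} T.-P.~Liu and Y.~Zeng, \emph{Large time behavior of solutions for general quasilinear hyperbolic-parabolic systems of conservation laws}, Mem. Amer. Math. Soc. \textbf{125} (1997), no.~599.
\bibitem{VZ} J.~L.~V\'azquez and E.~Zuazua, \emph{Large time behavior for a simplified 1D model of fluid--solid interaction}, Comm. Partial Differential Equations \textbf{28} (2003), 1705--1738.
\end{thebibliography}

\end{document}
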